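\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{hyperref}

\title{Random sparsification and local-global convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{fact}{Fact}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\seq}[1]{{\boldsymbol{\mathsf{#1}}}}
\newcommand{\cA}{\mathcal{A}}
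\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Esum}{\E\sum_{e\in\partial o}}
\newcommand{\Hedge}{H^{\mathrm{edge}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\TC}{TC}

\begin{document}

\maketitle

\begin{abstract}
Action convergence is a notion of convergence for graphs of arbitrary density.
Local-global convergence, which tests the local statistics of all vertex colorings, is a standard notion for graphs with linearly many edges.
We show that the two notions are linked by sampling.
A sequence of regular graphs of growing degree is action convergent if and only if, for every $c$, its random subgraphs of average degree $c$ are local-global convergent.
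The same holds for all weighted graphs with bounded weighted degrees and vanishing weights.
We assume no density, symmetry or expansion.
The equivalence follows from a comparison theorem, which states that random sparsification preserves and reflects the natural orders of the two theories.
In particular, every coloring of an Erd\H{o}s--R\'enyi graph can be imitated in the random subgraph of the same average degree of any regular graph of growing degree.
We also obtain new convergent sequences, such as percolated hypercubes and the graphs built from them by gadget construction.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

The theory of graph limits is best developed at its two ends, for dense graphs and for graphs of bounded degree.
One of its main aims is to connect these ends and to cover the densities between them.
This is the purpose of structural convergence of Ne\v{s}et\v{r}il and Ossona de Mendez~\cite{unified} and of action convergence of Backhausz and Szegedy~\cite{action}.

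For sparse graphs, local statistics do not determine parameters such as the independence ratio or the maximum cut.
These are captured by \emph{local-global convergence}~\cite{BR,HLS}, which considers the local statistics of all colorings.
In the structural framework, it corresponds to testing local formulas on all monadic lifts~\cite{lifts}.
Examples of local-global convergent sequences are scarce.
Convergence was conjectured for the basic random models in~\cite{BR,HLS}, but we know of no proof in the literature even for the Erd\H{o}s--R\'enyi graphs $G(n,c/n)$.

Hartman, Hons and Ne\v{s}et\v{r}il~\cite{gadget} proposed to obtain convergent sequences from operations that preserve convergence, and they studied gadget construction in this role.
Here we consider an operation that leads from graphs of any growing degree to sparse graphs.
It is \emph{random sparsification}, or percolation, which keeps the edges of a host graph independently so that the average degree becomes a constant.
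We ask which property of the hosts makes the resulting sequence local-global convergent.
Known results concern special hosts or special parameters.
They include the giant component for dense hosts~\cite{BBCR}, optima and free energies of particular models for the complete host~\cite{BGT,Panchenko}, and, in a related Gaussian setting, the free energy at high temperature for general hosts~\cite{Hachem}.

We give a complete answer.
Random sparsification turns action convergent hosts into local-global convergent graphs (Corollary~\ref{cor:preservation}).
Conversely, if the sparsifications converge for all average degrees, then the hosts are action convergent (Theorem~\ref{thm:inverse}).
Both directions hold in a one-sided form.
If one sequence of hosts can imitate the action of another, then its sparsification can imitate all colorings of the other sparsification (Theorem~\ref{thm:monotone}), and the converse holds as well.
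The two hosts may have unrelated sizes and degrees.

As an application, we show that the Erd\H{o}s--R\'enyi graph is the least among the sparsifications of regular hosts (Corollary~\ref{cor:least}).
For instance, a random subgraph of average degree $c$ of \emph{any} regular graph of growing degree has independence ratio at least $(2-o_c(1))\log c/c$.
We also prove local-global convergence of percolated hypercubes and of percolated convergent dense graphs, which include $G(n,c/n)$ (Examples~\ref{ex:dense} and~\ref{ex:cube}).
The convergence survives gadget construction with a fixed gadget (Corollary~\ref{cor:gadget}).

The proof passes from a coloring of one sparsification to a process on a labeled Galton--Watson tree, and from there to the other sparsification.
It builds on Bowen's $f$-invariant and its first moment interpretation~\cite{Bowen}, on the edge-vertex entropy inequality~\cite{typical}, and on the planting method~\cite{ACO}.
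The closest earlier result is a sufficient condition of second moment type for a process to appear on random regular graphs~\cite{BBS}.
To move a coloring between two hosts, we need a condition that is both necessary and sufficient, and that depends on the host only through its action.
Other borrowed ideas are credited where they are used.

\paragraph*{Organization}
Section~\ref{sec:prelim} fixes the notation and collects standard tools.
In Section~\ref{sec:preservation}, we state the main theorem and reduce it to three propositions.
Section~\ref{sec:counting} contains a first moment formula, and the propositions are proved in Sections~\ref{sec:extraction}, \ref{sec:entropy} and~\ref{sec:realization}.
The inverse theorem is in Section~\ref{sec:inverse} and the applications are in Section~\ref{sec:applications}.
We close with open problems.

\section{Preliminaries}\label{sec:prelim}

We write $[q]=\{1,\dots,q\}$.
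Graphs may have parallel edges but no loops.
Sequences are denoted by boldface sans-serif letters, e.g.\ $\seq{G}=(G_n)_{n\in\N}$.
We usually omit the index $n$ and write $V$ for the current vertex set and $N$ for its size.
We always assume that $N\to\infty$.
Norms and inner products of functions on $V$ refer to the uniform probability measure.

The ball $B_r(v)$ consists of the vertices at distance at most $r$ from $v$ and the edges with an end at distance less than $r$.
For an edge $e=uv$, we write $B_r(e)$ for the set of vertices at distance less than $r$ from $u$ or $v$.

We use $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy, with natural logarithms.
The \emph{total correlation} $\TC(A_1,\dots,A_d)$ is the relative entropy of the joint law with respect to the product of the marginals.
We often use the variational formula
\begin{equation}\label{eq:DV}
    \KL(P\,\|\,P')=\sup_g\big(\E_P\, g-\log\E_{P'}\,e^g\big),
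\end{equation}
in which bounded continuous functions $g$ suffice.

\subsection{Local-global convergence}

The \emph{$r$-statistic} of a coloring $\sigma:V(G)\to[q]$ is the law of the colored ball $B_r(v)$ for a uniformly random vertex $v$.
Let $Q_{r,q}(G)$ be the set of $r$-statistics of all $q$-colorings of $G$.
Statistics are compared in total variation.

\begin{definition}[Local-global order and convergence]
    For sequences of random graphs, we write $\seq{G}\preceq\seq{G}'$ if for all $r,q$ we have
    \[
        \sup_{\mu\in Q_{r,q}(G_n)}\dist\big(\mu,Q_{r,q}(G'_n)\big)\to0\quad\text{in probability}.
    \]
    The sequence $\seq{G}$ is \emph{local-global convergent} if for all $r,q$ the sets $Q_{r,q}(G_n)$ converge in probability, in the Hausdorff metric, to a non-random set.
\end{definition}

\subsection{Hosts and their sparsifications}

\begin{definition}[Hosts and sparsification]
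    A \emph{sequence of hosts} $\seq{K}$ consists of symmetric non-negative matrices $K_n$ on sets $V_n$ with zero diagonal.
    We require that all row sums are bounded by a constant $D$ and that the largest entry of $K_n$ tends to $0$.
    The \emph{sparsification} $\GG(K)$ is the random graph on $V$ in which the pairs $xy$ carry independent Poisson numbers of edges with means $K(x,y)$.
\end{definition}

The main example is the adjacency matrix of a $\Delta_n$-regular graph multiplied by $c/\Delta_n$, where $\Delta_n\to\infty$ arbitrarily slowly.

The \emph{$k$-profile} $S_k(K)$ is the set of laws of $(f_1,\dots,f_k,Kf_1,\dots,Kf_k)(x)$, where $x$ is uniform in $V$ and the $f_i$ range over functions $V\to[-1,1]$.
These laws are compared in the L\'evy--Prokhorov metric.

\begin{definition}[Action order and convergence]
    We write $\seq{K}\preceq\seq{K}'$ if $\sup_{\mu\in S_k(K_n)}\dist(\mu,S_k(K'_n))\to0$ for every $k$.
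    The sequence $\seq{K}$ is \emph{action convergent}~\cite{action} if the sets $S_k(K_n)$ form a Cauchy sequence in the Hausdorff metric for every $k$.
\end{definition}

Thus, $\seq{K}$ is action convergent if and only if any two of its subsequences are related by $\preceq$.

\subsection{Standard tools}

An \emph{edit} is the addition or deletion of one edge.

\begin{fact}\label{fact:concentration}
    If an edit changes $f$ by at most $1$, then $\log\E\, e^{s(f-\E f)}\le DNs^2$ for $|s|\le1$, where $f$ is evaluated on $\GG(K)$.
    Indeed, for a single Poisson variable of mean $p$, symmetrization gives the bound $2p(\cosh s-1)\le2ps^2$.
    The general case follows by exposing the pairs one at a time.
\end{fact}

\begin{fact}\label{fact:tame}
    Call a graph \emph{tame} if $\sum_x\deg(x)^3\le C_DN$, where $C_D$ is one plus the third moment of the Poisson law with mean $D$.
    By Chebyshev's inequality, $\GG(K)$ is tame asymptotically almost surely (a.a.s.).
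    In a tame graph, a set of $\delta N$ vertices meets $O(\sqrt\delta N)$ edges.
    Hence, $\delta N$ edits change every $r$-statistic by an amount that tends to $0$ with $\delta$, uniformly over tame graphs.
    Similarly, the $r$-statistics of $q$-colorings of tame graphs form a totally bounded set.
\end{fact}

\begin{fact}\label{fact:cycles}
    Fix $L$ and $\delta>0$.
    The expected number $m$ of cycles of length at most $L$ in $\GG(K)$ is $O(N\max K)=o(N)$.
    The probability that $j$ of them are edge-disjoint is at most $m^j/j!$, which is $e^{-\omega(N)}$ for $j\ge\delta N$.
\end{fact}

\begin{fact}\label{fact:permanent}
    Let $A$ be a non-negative $m\times m$ matrix.
    For every doubly stochastic matrix $P$, we have
    \begin{equation}\label{eq:perlower}
        \log\per A\ge\sum P_{ij}\log(A_{ij}/P_{ij})-m.
    \end{equation}
    This follows by the weighted AM--GM inequality from the bound $\per A\ge\frac{m!}{m^m}\inf_{y>0}\prod_i(Ay)_i/\prod_jy_j$ of Gurvits~\cite{Gurvits}.
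    If the largest entry $\delta$ of $A$ tends to $0$, then
    \begin{equation}\label{eq:perupper}
        \log\per A\le\sum A_{ij}-2m+o(m).
    \end{equation}
    To see this, follow~\cite{Radhakrishnan} and let the rows, in random order, choose unused columns proportionally to $A$.
    Jensen's inequality gives $\log\per A\le\sum_i\int_0^1\log(\delta+sr_i)\,ds$, where $r_i$ are the row sums.
    Now use $\delta+sr\le(s+\sqrt\delta)(r+\sqrt\delta)$ and $\log x\le x-1$.
\end{fact}

\begin{remark}
    The simple graph containing each pair $xy$ independently with probability $K(x,y)$ can be coupled with $\GG(K)$ so that they differ by $o(N)$ edits.
    By Fact~\ref{fact:tame}, our theorems apply equally to this model.
\end{remark}

\section{Preservation of convergence}\label{sec:preservation}

In this section, we state our main result and derive it from three propositions about processes on trees.

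\begin{theorem}\label{thm:monotone}
    Let $\seq{K}$ and $\seq{K}'$ be sequences of hosts with $\seq{K}\preceq\seq{K}'$.
    Then $\GG(\seq{K})\preceq\GG(\seq{K}')$.
\end{theorem}

\begin{corollary}\label{cor:preservation}
    If a sequence of hosts $\seq{K}$ is action convergent, then $\GG(\seq{K})$ is local-global convergent.
\end{corollary}
\begin{proof}
    Let $\seq{G},\seq{G}'$ be independent copies of $\GG(\seq{K})$.
    Apply Theorem~\ref{thm:monotone} to all pairs of subsequences.
    It shows that the Hausdorff distance between $Q_{r,q}(G_n)$ and $Q_{r,q}(G'_m)$ tends to $0$ in probability as $n,m\to\infty$.
    By Fubini's theorem, we can fix outcomes $Q_n$ of $Q_{r,q}(G'_n)$ whose distance from $Q_{r,q}(G_n)$ tends to $0$ in probability.
    The sets $Q_n$ form a Cauchy sequence, so they converge.
\end{proof}

\subsection{Limit trees}

The information that we carry from one host to another is a labeling of vertices by points of the compact space $\Omega=[0,1]^\N$.

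\begin{definition}[Equitable labeling]
    A sequence of maps $a:V\to\Omega$ is an \emph{equitable labeling} of $\seq{K}$ with limit $(\lambda,\eta)$ if
    \begin{enumerate}[(i)]
        \item $\frac1N\sum_x\delta_{a_x}\to\lambda$ and $\frac1N\sum_{x,y}K(x,y)\delta_{(a_x,a_y)}\to\eta$ weakly,
        \item for every $\psi\in C(\Omega)$ there is $\psi'\in C(\Omega)$ with $\|K(\psi\circ a)-\psi'\circ a\|_1\to0$.
    \end{enumerate}
\end{definition}

The measure $\eta$ is symmetric and has the form $\lambda(d\alpha)\kappa(\alpha,d\alpha')$ with $\kappa(\alpha,\Omega)\le D$.
We write $\bar d$ for its total mass.
Necessarily, $\psi'=\kappa\psi$ almost everywhere, so $|\psi'|\le D\|\psi\|_\infty$ on the support of $\lambda$.
It therefore suffices to check (ii) for a family with dense span.

\begin{lemma}\label{lem:transfer}
    If $\seq{K}\preceq\seq{K}'$ and $\seq{K}$ has an equitable labeling, then $\seq{K}'$ has one with the same limit.
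\end{lemma}
\begin{proof}
    Let $\psi_1,\psi_2,\dots$ be dense in the unit ball of $C(\Omega)$.
    Apply the definition of $\preceq$ to the first $k$ coordinates of $a$ and to $\psi_1\circ a,\dots,\psi_k\circ a$, where $k\to\infty$ slowly.
    We obtain a labeling $a'$ and functions $f_j$ on $V'$ such that the law of $(a',f_j,K'f_j)$ tends to the law of $(\alpha,\psi_j(\alpha),\psi_j'(\alpha))$ for $\alpha\sim\lambda$.
    Thus, $f_j-\psi_j\circ a'$ and $K'f_j-\psi'_j\circ a'$ tend to $0$ in $L^1$.
    As $K'$ is bounded on $L^1$, this gives (ii), and then (i) follows by testing against products.
\end{proof}

The \emph{limit tree} of an equitable labeling is the following random labeled tree $T$.
The label $a_o$ of the root $o$ has law $\lambda$.
The labels of the children of a vertex labeled $\alpha$ form a Poisson process with intensity $\kappa(\alpha,\cdot)$.

A \emph{test function} is a $[0,1]$-valued function of a rooted, labeled and colored graph with the following properties for some $r$ and $M$.
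It depends only on the $r$-ball of the root, it vanishes if this ball has more than $M$ edges, and it reads finitely many coordinates of the labels, in which it is Lipschitz.
If the labels are fixed, then one edit changes the value of a test function at only $O(1)$ roots.

\begin{lemma}\label{lem:locallimit}
    Let $a$ be equitable and let $g$ be a test function that ignores colors.
    For every $\eps>0$, the average of $g$ over the roots of $(\GG(K),a)$ is within $\eps$ of $\E\, g(T)$ with probability $1-e^{-\Omega(N)}$.
\end{lemma}
\begin{proof}
    Explore a ball around a uniform root.
    The neighbors of $x$ form a Poisson process with intensity $K(x,\cdot)$.
    By (ii), the intensity of their labels is close to $\kappa(a_x,\cdot)$ for all but $o(N)$ vertices $x$.
    The exploration a.a.s.\ avoids the exceptional vertices, since the row sums are bounded, and closes no cycle, since $\max K\to0$.
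    Thus the expectation converges.
    The concentration is Fact~\ref{fact:concentration}.
\end{proof}

\subsection{Processes and their entropies}

A \emph{process} is a random coloring $X:V(T)\to[q]$ such that the labeled colored tree is unimodular~\cite{AL}.
We give the edges of $T$ \emph{marks} $(\theta,U)$, independently of each other and of $(T,X)$.
Here $\theta(u,v)=-\theta(v,u)$ is uniform in $[-1,1]$, and $U$ is uniform in $[0,1]$ and independent of $\theta$.
The \emph{environment} $\omega$ is the tree with its labels and marks.
The subscript in $H_\omega$, $I_\omega$, $\TC_\omega$ means that the quantity is computed under the conditional law of $X$ given $\omega$.
This law depends neither on the marks nor, by unimodularity, on the choice of the root.

For a directed edge $e=(u,v)$, let $\bar e=(v,u)$ and let $T_e$ be the component of $u$ in $T-e$.
The \emph{children} of $e$ are the edges $(w,u)$ with $w\ne v$, and its \emph{descendants} are its children, their children, and so on.
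Let $\partial o$ be the set of edges directed to $o$, listed in random order.
By unimodularity, we may exchange $e$ and $\bar e$ under $\Esum$.

A \emph{factor} $Y$ assigns to every directed edge $e$ an element $Y_e$ of a fixed finite set, as a measurable function of $(\omega,X)$ rooted at $e$.
We set
\[
    F(Y)=\E\, H_\omega\big((Y_e,Y_{\bar e})_{e\in\partial o}\big)-\frac12\Esum H_\omega(Y_e,Y_{\bar e}).
\]

\begin{definition}[Admissible process]
    A process $X$ is \emph{admissible} if the following conditions hold.
    \begin{itemize}
        \item[(A1)] There is a constant $C$ such that, given almost any $\omega$ and any edge $e$, the law of $(X_{T_e},X_{T_{\bar e}})$ has a density $W_e\in[1/C,C]$ with respect to the product of its marginals.
        \item[(A2)] Every factor $Y$ satisfies $F(Y)\ge0$.
    \end{itemize}
\end{definition}

Define \emph{heights} by $\tau_o=0$ and $\tau_u-\tau_v=\theta(u,v)$.
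We compare two entropies of a process:
\[
    F_R=\E\, H_\omega(X_{B_R(o)})-\frac12\Esum H_\omega(X_{B_R(e)}),
    \qquad
    h=\E\, H_\omega\big(X_o\mid X_w:\tau_w<0\big).
\]
The first one governs the expected number of colorings of $\GG(K)$ that resemble $X$.
The second one will bound their number in a graph where such a coloring was planted.

\subsection{Proof of Theorem~\ref{thm:monotone}}

\begin{proposition}\label{prop:extraction}
    Suppose that $\dist(\mu,Q_{r,q}(\GG(K_n)))\le\eps$ with probability bounded away from $0$, where $\eps>0$.
    Then a subsequence of $\seq{K}$ has an equitable labeling whose limit tree carries an admissible process with $r$-statistic within $2\eps$ of $\mu$.
\end{proposition}

\begin{proposition}\label{prop:entropy}
    Every admissible process satisfies $h\le\liminf_R F_R$.
\end{proposition}

\begin{proposition}\label{prop:realization}
    Let $X$ be a process with $h\le\liminf_RF_R$ on the limit tree of an equitable labeling of $\seq{K}$.
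    Then the distance of its $r$-statistic from $Q_{r,q}(\GG(K_n))$ tends to $0$ in probability for every $r$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
    Suppose that the conclusion fails for $r,q$.
    By the total boundedness from Fact~\ref{fact:tame}, there are $\eps>0$, a fixed $\mu$ and a subsequence on which
    \[
        \dist(\mu,Q_{r,q}(\GG(K_n)))\le\eps\quad\text{and}\quad\dist(\mu,Q_{r,q}(\GG(K'_n)))>3\eps
    \]
    with probability bounded away from $0$.
    Take the labeling and the process from Proposition~\ref{prop:extraction}.
    By Lemma~\ref{lem:transfer}, the corresponding subsequence of $\seq{K}'$ has an equitable labeling with the same limit tree.
    Propositions~\ref{prop:entropy} and~\ref{prop:realization} show that the second distance is a.a.s.\ at most $2\eps+o(1)$, a contradiction.
\end{proof}

\section{Counting decorations}\label{sec:counting}

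Here we compute the first moment that is needed for both Proposition~\ref{prop:extraction} and Proposition~\ref{prop:realization}.
We fix an equitable labeling $a$ of $\seq{K}$ with limit tree $T$.

\subsection{First moment}

Let $\cZ$ be a finite set with an involution $z\mapsto\bar z$ without fixed points.
A \emph{decoration} of a graph is a $q$-coloring together with a map $c$ from directed edges to $\cZ$ satisfying $c_{\bar e}=\overline{c_e}$.
Parallel edges are distinguishable.
Let $d_z(x)$ be the number of edges directed to $x$ with value $z$.
The \emph{type} $t_x$ of $x$ consists of its color and the numbers $d_z(x)$.

Fix a unimodular decoration $(X,c)$ of $T$.
Set $p_z(\alpha)=\E[d_z(o)\mid a_o=\alpha]$ and define measures on $\Omega^2$ by
\[
    \mu_z=\E\sum_{e=(u,o),\;c_e=z}\delta_{(a_o,a_u)},
    \qquad
    \rho_z(d\alpha,d\alpha')=p_z(\alpha)p_{\bar z}(\alpha')\eta(d\alpha,d\alpha').
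\]
We have $\mu_z\le\eta$, and the marginals of $\mu_z$ are $p_z\lambda$ and $p_{\bar z}\lambda$.
Hence, $w_z=d\mu_z/d\rho_z$ exists and $\log w_z$ is $\mu_z$-integrable.
We put
\[
    \Phi=H(t_o\mid a_o)-\E\sum_z\log d_z(o)!-\frac12\sum_z\int\log w_z\,d\mu_z-\bar d.
\]
For decorated graphs on $V$, we consider the following weak limits:
\begin{itemize}
    \item[(E1)] $\frac1N\sum_x\delta_{(a_x,t_x)}$ tends to the law of $(a_o,t_o)$,
    \item[(E2)] $\frac1N\sum_{e=(y,x),\,c_e=z}\delta_{(a_x,a_y)}\to\mu_z$ for each $z$,
    \item[(E3)] $\frac1N\sum_{x,y}K(x,y)d_z(x)d_{\bar z}(y)\delta_{(a_x,a_y)}\to\rho_z$ for each $z$.
\end{itemize}
The \emph{weight} of a set $\cD$ of decorated graphs on $V$ is the expected number of decorations of $\GG(K)$ that belong to $\cD$.

\begin{lemma}\label{lem:counting}
    \begin{enumerate}[(i)]
        \item If (E1)--(E3) hold uniformly on sets $\cD_n$, then their weight is at most $e^{N(\Phi+o(1))}$.
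        \item There are sets $\cD_n$ of tame decorated graphs with weight at least $e^{N(\Phi-o(1))}$ on which (E1) holds uniformly.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Give each vertex $x$ exactly $d_z(x)$ half-edges of kind $z$.
    A decorated graph arises by matching the kind $z$ with the kind $\bar z$ for each pair $\{z,\bar z\}$.
    By the form of the Poisson law, the weight equals
    \begin{equation}\label{eq:weight}
        e^{-N\bar d/2+o(N)}\sum_{(t_x)}\;\prod_{x,z}\frac1{d_z(x)!}\;\sum_{\text{matchings}}\;\prod_{\text{edges }xy}K(x,y),
    \end{equation}
    where the sums are restricted to $\cD_n$.
    Write $S$ for the sum of the first two terms of $\Phi$, and $|\mu_z|$ for the mass of $\mu_z$.
    Note that $\sum_z|\mu_z|=\bar d$.

    (i) Fix the types, a pair $\{z,\bar z\}$ and a continuous function $w>0$ on $\Omega^2$.
    Apply~\eqref{eq:perupper} to the matrix indexed by half-edges with entries $K(x,y)w(a_x,a_y)$.
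    By (E2) and (E3), the matchings of these two kinds contribute at most
    \[
        \exp N\Big(\int w\,d\rho_z-2|\mu_z|-\int\log w\,d\mu_z+o(1)\Big).
    \]
    By~\eqref{eq:DV}, the infimum of the expression in parentheses over $w$ is $-|\mu_z|-\int\log w_z\,d\mu_z$.
    Next, let $g(\alpha,t)$ be bounded and continuous with $\sum_te^{g(\alpha,t)}/\prod_zd_z!=1$ for all $\alpha$.
    By (E1), the sum of $\prod1/d_z(x)!$ over the allowed types is at most $\exp(-N\E\, g(a_o,t_o)+o(N))$.
    The infimum of $-\E\, g$ is $S$, again by~\eqref{eq:DV}.

    (ii) Approximate the conditional law of $t_o$ given $a_o$ by continuous kernels that are positive on a finite set of types and zero elsewhere.
    We require convergence of the joint laws in total variation and of the third moments of the degree, which implies convergence of the entropies.
    Approximate $w_z$ by continuous functions $w\ge0$ so that both $w$ and $w\log w$ converge in $L^1(\rho_z)$.
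    We let all approximations improve sufficiently slowly with $n$, those of $w_z$ more slowly than the kernels.

    Choose the types $t_x$ independently from the kernel at $a_x$.
    By the law of large numbers, a.a.s.\ the degrees are tame, (E1) and (E3) hold, and the probability of the chosen assignment is $\exp(-NH(t_o\mid a_o)+o(N))$.
    Consider the matrix $A^0$ with entries $K(x,y)w(a_x,a_y)$ between half-edges of kinds $z$ and $\bar z$.
    We have
    \[
        \int w_z(\alpha,\alpha')p_{\bar z}(\alpha')\kappa(\alpha,d\alpha')=1\quad\text{for $p_z\lambda$-almost every }\alpha.
    \]
    So by equitability and Chebyshev's inequality (using $\max K\to0$), a.a.s.\ the row and column sums of $A^0$ differ from $1$ by $o(N)$ in total.
    The assignments with all these properties contribute at least $e^{N(S-o(1))}$ to the sum of $\prod1/d_z(x)!$.

    Fix such an assignment and regard $K$ as a matrix indexed by half-edges.
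    Its entries sum to $O(N)$.
    Scale down the rows and then the columns of $A^0$ whose sums exceed $1$.
    The resulting matrix $A$ has lost mass $o(N)$.
    Decreasing $u$ to $u'$ increases $u\log u$ by at most $2\sqrt{u-u'}$, so the Cauchy--Schwarz inequality gives
    \[
        \sum A\log(A/K)\le N\int\log w_z\,d\mu_z+o(N).
    \]
    Pad the matrices by zeros to order $m=N|\mu_z|+o(N)$.
    Let $b_i,b'_j\in[0,1]$ be the deficits of the rows and columns of $A$, and let $b=o(N)$ be their common sum.
    The matrix $P_{ij}=A_{ij}+b_ib'_j/b$ is doubly stochastic (take $P=A$ if $b=0$).
    Let $L\to\infty$ slowly and add $e^{-L}/m$ to each entry of $K$.
    By~\eqref{eq:perlower} and the log-sum inequality, the logarithm of the resulting permanent is at least
    \[
        \sum A\log(K/A)-bL+b\log(b/m)-m\ge-N\Big(\int\log w_z\,d\mu_z+|\mu_z|+o(1)\Big).
    \]
    On the other hand, this permanent is at most $\sum_Me^{-L(m-|M|)}\prod_MK$, where $M$ runs over partial matchings.
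    Since $\sum_M\prod_MK\le e^{O(N)}$, the matchings with $m-|M|>N/\sqrt L$ are negligible.

    We thus obtain the required lower bound on~\eqref{eq:weight}, except that $o(N)$ half-edges are unmatched.
    Discard them and let $\cD_n$ be the set of resulting decorated graphs.
    Each of them comes from at most $e^{o(N)}$ assignments of types, and discarding half-edges only decreases the factorials.
\end{proof}

\subsection{Entropy form}

Let $\cP_1,\cP_2,\dots$ be refining finite partitions of $\Omega$ into \emph{cells} with $\lambda$-null boundaries and diameters tending to $0$.
Let $a_*$ be the list of labels of $o$ and its neighbors.
We write $\Hedge$ for entropy under the edge-rooted law, that is, under $\bar d^{-1}\Esum$ with $e=(u,o)$.
If $\bar d=0$, the terms with $\Hedge$ are absent.

\begin{lemma}\label{lem:entropyform}
    We have $\Phi\ge\Phi_0$, where
    \[
        \Phi_0=H\big(X_o,(c_e)_{e\in\partial o}\mid a_*\big)-\frac{\bar d}2\Hedge(c_e\mid a_o,a_u).
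    \]
    If $q=1$ and we append to each $c_e$ the $\cP_j$-cells of the labels of its ends, then the resulting values of $\Phi$ tend to $\Phi_0$ as $j\to\infty$.
\end{lemma}
\begin{proof}
    Let $\Lambda$ be the mean relative entropy, given $a_o$, of $(d_z(o))_z$ with respect to independent Poisson variables with means $p_z(a_o)$.
    The density $d\mu_z/d\eta$ is the conditional probability that $c_e=z$.
    Substituting this into the definition gives
    \[
        \Phi=H\big(X_o\mid(d_z(o))_z,a_o\big)+\frac{\bar d}2\Hedge(c_e\mid a_o,a_u)-\Lambda.
    \]
    Let $\Lambda^*$ be the mean relative entropy of the point process $\{(a_u,c_e):e\in\partial o\}$ with respect to the Poisson process with the same conditional intensity.
    The labels alone form a Poisson process, so
    \[
        \Lambda^*=\bar d\,\Hedge(c_e\mid a_o,a_u)-H\big((c_e)_{e\in\partial o}\mid a_*\big).
    \]
    Data processing gives $\Lambda\le\Lambda^*$, and the inequality follows.
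    With the cells appended, the counts $d_z(o)$ generate the point process as $j\to\infty$, so $\Lambda$ increases to $\Lambda^*$.
\end{proof}

To condition on the whole environment, we put a finite approximation of it into the decoration.
Let $m^k_e$ be the mark of $e$ rounded to the $k$-th dyadic grid.
It is uniform on a set of some size $\ell_k$, and $m^k_e\ne m^k_{\bar e}$.
The \emph{$k$-code} $\zeta^k_e$ is the isomorphism type of $T_e$ cut at depth $k$, with labels replaced by their $\cP_k$-cells and marks by their roundings.
In the code, a vertex with more than $k$ children is flagged and loses its descendants.
There are finitely many $k$-codes.
The code of $e=(u,v)$ is determined by the cell of $a_u$ and by the codes and rounded marks of the children of $e$.

\begin{lemma}\label{lem:environment}
    Let $c_e=(m^k_e,\zeta^k_e,\zeta^k_{\bar e},Y_e,Y_{\bar e})$.
    As $k\to\infty$, the quantity $\Phi_0-\frac{\bar d}2\log\ell_k$ tends
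    \begin{enumerate}[(i)]
        \item to $F(Y)$ if $Y$ is a fixed factor and the decoration has a single vertex color,
        \item to $F_R$ if the vertex colors are $X$ and $Y_e$ records the colors on the top $R$ levels of $\zeta^k_e$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Given $a_*$, the rounded marks and the codes of the edges in $\partial o$ are independent, and they determine the codes of the reversed edges.
    Their entropy is $\bar d(\log\ell_k+\Hedge(\zeta^k_e\mid a_u))$.
    Under the edge-rooted law, $T_e$ and $T_{\bar e}$ are independent Galton--Watson trees given $a_o,a_u$.
    So the conditional entropy of $(m^k_e,\zeta^k_e,\zeta^k_{\bar e})$ is $\log\ell_k+2\Hedge(\zeta^k_e\mid a_u)$.
    These terms contribute exactly $\frac{\bar d}2\log\ell_k$ to $\Phi_0$.

    By the chain rule, the remaining terms are the entropies of the other data, conditioned on $\sigma$-algebras that increase to $\sigma(\omega)$.
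    Martingale convergence gives (i).
    In (ii), with probability tending to $1$ the codes show the whole balls $B_R(o)$ and $B_R(e)$ and distinguish their vertices by marks.
    The other data are then $X_{B_R(o)}$ and $X_{B_R(e)}$.
    The entropies are dominated by $\log q$ times the sizes of the balls, so the same argument applies.
\end{proof}

\section{From colorings to processes}\label{sec:extraction}

Here we prove Proposition~\ref{prop:extraction}.
A coloring may exploit any structure of the host, so the labeling has to be derived from the coloring.
We label each vertex by the $K$-averages of all local observables, including those that read earlier labels.
The point is that such labels have only $e^{o(N)}$ essentially different values; compare~\cite{BM}.

\paragraph{Smoothing the coloring}
Let $f(G,\sigma)$ be the least number of edits after which the $r$-statistic of $\sigma$ is within $\eps$ of $\mu$, or $N$ if that is smaller.
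Let $G=\GG(K)$.
By the assumption and Fact~\ref{fact:concentration}, a.a.s.\ $\min_\sigma f(G,\sigma)=o(N)$.
Given $G$, choose $\sigma$ with probability proportional to $e^{-\beta f(G,\sigma)}$.
Then a.a.s.\ $f(G,\sigma)\le N(1+\log q)/\beta+o(N)$.
By Fact~\ref{fact:tame}, we can fix $\beta$ so that the $r$-statistic of $\sigma$ is a.a.s.\ within $2\eps$ of $\mu$.
One edit changes $\Pr[\sigma\mid G]$ by a factor of at most $C_0=e^{2\beta}$.

\paragraph{Labels}
Take a countable dense family $g_1,g_2,\dots$ of test functions, including those of radius $0$.
List it, with repetitions, so that $g_j$ reads only the first $j-1$ coordinates of labels.
We view $g_j$ as a function of the root and define random labels recursively by
\begin{equation}\label{eq:labels}
    a^j=Kg_j/D.
\end{equation}
If we edit one edge and keep $\sigma$, then by induction each $a^j$ changes by $o(1)$ uniformly, and each $g_j$ changes by $o(1)$ outside $O(1)$ roots.

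For two functions $g,g'$ of positive radius from the family, put
\[
    A=\frac1N\sum_{\text{directed edges }e=(x,y)}g(G-e,x)\,g'(G-e,y),
    \qquad
    B=\langle g,Kg'\rangle.
\]
Both quantities are bounded, and one edit changes them by $o(1)$.
Let $\varphi=(A-C_0B)_+$.
A Poisson variable $\xi$ with mean $p$ satisfies $\E[\xi\, u(\xi)]=p\,\E\, u(\xi+1)$.
Applying this to each pair $xy$ gives $\E[\varphi A]\le C_0\E[\varphi B]+o(1)$, that is, $\E\varphi^2\to0$.
The same argument works for $(B-C_0A)_+$.
Thus, a.a.s.
\begin{equation}\label{eq:comparison}
    B/C_0-o(1)\le A\le C_0B+o(1).
\end{equation}

Since $\operatorname{tr}K^2\le DN\max K=o(N)$, only $o(N)$ eigenvalues of $K$ exceed a fixed $\delta>0$ in absolute value.
Hence, the set $\{Kg:g\in[0,1]^V\}$ has a $2\delta$-net of size $e^{o(N)}$.
Split the probability space according to the approximate values of $a^1,\dots,a^j$ and of the averages of $g_1,\dots,g_j$.
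Let $j\to\infty$ and $\delta\to0$ slowly.
We find events $\cE_n$ of probability $e^{-o(N)}$ with the following properties.
On $\cE_n$, the graph is tame, all the a.a.s.\ statements above hold, each average of $g_j$ is constant up to $o(1)$, and each $a^j$ is within $o(1)$ of a fixed function in $L^1$.

From now on, $a$ denotes this fixed labeling.
By Fact~\ref{fact:tame}, the replacement changes each $g_j$ by $o(1)$ in $L^1$.
Pass to a subsequence on which all the averages converge.
Equation~\eqref{eq:labels} for functions of radius $0$ shows that $a$ is equitable.
The failure probability in Lemma~\ref{lem:locallimit} is much smaller than $\Pr[\cE_n]$, so on $\cE_n$ the labeled graphs converge locally to the limit tree $T$.
Therefore, $(G,a,\sigma)$ converges locally to a process $X$ on $T$, and its $r$-statistic is within $2\eps$ of $\mu$.

\paragraph{Condition (A1)}
Let $P_\alpha$ be the law of $(T,X)$ given $a_o=\alpha$, and let $\bar g_j(\alpha)=\int g_j\,dP_\alpha$.
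For $\psi\in C(\Omega)$, we have
\[
    \int\psi(\alpha)D\alpha^j\,d\lambda=\lim\langle\psi\circ a,Kg_j\rangle=\lim\langle K(\psi\circ a),g_j\rangle=\int(\kappa\psi)\bar g_j\,d\lambda=\int\psi\,\kappa\bar g_j\,d\lambda.
\]
So $D\alpha^j=\kappa\bar g_j(\alpha)$, and $\langle g_i,Kg_j\rangle\to\int\bar g_i(\alpha)\bar g_j(\alpha')\,d\eta$.
In other words, on $\cE_n$ we have
\begin{equation}\label{eq:pairs}
    \frac1N\sum_{x,y}K(x,y)\,\delta_{((G,x),(G,y))}\to\int P_\alpha\otimes P_{\alpha'}\,\eta(d\alpha,d\alpha').
\end{equation}
By~\eqref{eq:comparison}, the measure of the two colored trees $T_e,T_{\bar e}$ under $\Esum$ has a density in $[1/C_0,C_0]$ with respect to the right side.
Under the right side, the two colorings are independent given the two labeled trees.
Conditioning on the trees gives (A1) with $C=C_0^6$.

\paragraph{Condition (A2)}
By Fano's inequality, $F(Y)$ is continuous under convergence in probability of factors with a fixed range.
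We may thus assume that $Y_e$ is an almost surely continuous function of a bounded neighborhood of $e$.
Take the decoration $c$ from Lemma~\ref{lem:environment}(i) and append the $\cP_j$-cells of the ends.
It is given by an almost surely continuous local rule.

Give the edges of $G$ independent marks and apply this rule to $(G,a,\sigma)$.
We claim that, conditionally on $\cE_n$, a.a.s.\ (E1)--(E3) hold.
Tameness allows us to ignore the balls with large degrees, and then Chebyshev's inequality allows us to average over the marks.
Now (E1) and (E2) follow from local convergence.
Condition (E3) follows from~\eqref{eq:pairs}, because the pairs at bounded distance in $G$ have total $K$-weight $o(N)$ and the other pairs see independent marks.

So with probability $e^{-o(N)}$ the marked graph has a decoration that satisfies (E1)--(E3) and agrees with the rounded marks.
A given decoration agrees with them with probability $\ell_k^{-N(\bar d/2+o(1))}$.
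Lemma~\ref{lem:counting}(i) yields $\Phi\ge\frac{\bar d}2\log\ell_k$.
Let $j\to\infty$ and then $k\to\infty$.
Lemmas~\ref{lem:entropyform} and~\ref{lem:environment} give $F(Y)\ge0$, which proves Proposition~\ref{prop:extraction}.\qed

\section{Entropy of admissible processes}\label{sec:entropy}

In this section, we prove Proposition~\ref{prop:entropy}.
We fix an admissible process $X$.

A \emph{system} $\cA$ assigns to every directed edge $e$ a $\sigma$-algebra $\cA_e\subseteq\sigma(X_{T_e})$, taken modulo null sets, that depends measurably on $\omega$ rooted at $e$.
(Each $\sigma$-algebra below is generated by its conditional probabilities of cylinder events, and these are measurable functions of $(\omega,X)$.)
We put
\[
    \Gamma(\cA)=\frac12\Esum I_\omega(\cA_e;\cA_{\bar e})-\E\TC_\omega\big((\cA_e)_{e\in\partial o}\big).
\]
Both terms are finite by (A1).

Let $\cF_s=\sigma(X_w:\tau_w\le s)$ and $\cF^e_s=\sigma(X_w:w\in T_e,\tau_w\le s)$.
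The \emph{tail system} is $\cT_e=\bigcap_s\cF^e_s$.
It does not depend on the root, as changing the root shifts all heights by a constant.
By (A1), the joint law of $X_o$ and the colorings $X_{T_e}$, $e\in\partial o$, is absolutely continuous with respect to the product of the marginals.
For independent $\sigma$-algebras, decreasing intersections commute with finite joins.
Consequently,
\begin{equation}\label{eq:tail}
    \cT_e=\bigvee_{e'\text{ child of }e}\cT_{e'},
    \qquad
    \cF_{-\infty}:=\bigcap_s\cF_s=\bigvee_{e\in\partial o}\cT_e,
\end{equation}
and $\cF_{-\infty}=\cT_e\vee\cT_{\bar e}$ for each $e$.
Proposition~\ref{prop:entropy} is the combination of the following two lemmas.

\begin{lemma}\label{lem:heights}
    We have $\liminf_RF_R\ge h+\Gamma(\cT)$.
\end{lemma}

\begin{lemma}\label{lem:pruning}
    We have $\Gamma(\cT)\ge0$.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:heights}}

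Entropies conditioned on a random past go back to Kieffer~\cite{Kieffer}; see~\cite{AP} for trees.
Our heights are inspired by spatial coupling~\cite{KRU}.
Their independent increments ensure that different branches deliver information at different times, so that their contributions add up.

Write $Y=X_{B_R(o)}$ and $Y_e=X_{B_R(e)}$.
For $\delta>0$, define
\[
    J_e=\frac1\delta\int_{-\infty}^\infty I_\omega\big(Y_e;\cF^e_{s+\delta}\mid\cF_s\big)\,ds.
\]
If $Y'$ is the coloring of a finite set, then telescoping gives
\begin{equation}\label{eq:telescope}
    H_\omega(Y'\mid\cF_{-\infty})=\frac1\delta\int_{-\infty}^\infty I_\omega(Y';\cF_{s+\delta}\mid\cF_s)\,ds.
\end{equation}
In particular, $J_e\le|B_R(e)|\log q$ for any choice of heights.
Shifting one increment $\theta$ by $\delta$ changes its law by at most $\delta$ in total variation.
So if we compute each $J_e$ after shifting some increments at $o$ by $\delta$, then $\Esum J_e$ changes by $O_R(\delta)$.

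Apply~\eqref{eq:telescope} to $Y_e$.
Pass from $\cF_s$ to $\cF_{s+\delta}$ first in $T_e$ and then in $T_{\bar e}$.
The first step contributes $J_e$.
The second contributes $J_{\bar e}$ computed with the heights in $T_e$ lowered by $\delta$.
Hence,
\[
    \frac12\Esum H_\omega(Y_e\mid\cF_{-\infty})=\Esum J_e+O_R(\delta).
\]
Now apply~\eqref{eq:telescope} to $Y$, advancing first at $o$ and then in the branches one by one.
The root contributes $\frac1\delta\int_{-\delta}^0H_\omega(X_o\mid\cF_s)\,ds$, whose mean is at least $h$.
As $Y$ determines $Y_e$, the branch $T_e$ contributes at least $J_e$ computed with the root and the preceding branches lowered by $\delta$.
Letting $\delta\to0$, we get
\[
    \E\, H_\omega(Y\mid\cF_{-\infty})-\frac12\Esum H_\omega(Y_e\mid\cF_{-\infty})\ge h.
\]

It remains to add the information in $\cF_{-\infty}$.
By~\eqref{eq:tail} and the chain rule,
\begin{align*}
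    I_\omega(Y;\cF_{-\infty})&\ge\sum_{e\in\partial o}I_\omega(Y_e;\cT_e)-\TC_\omega\big((\cT_e)_{e\in\partial o}\big),\\
    I_\omega(Y_e;\cF_{-\infty})&=I_\omega(Y_e;\cT_e)+I_\omega(Y_e;\cT_{\bar e})-I_\omega(\cT_e;\cT_{\bar e})+I_\omega(\cT_e;\cT_{\bar e}\mid Y_e).
\end{align*}
Therefore, $F_R\ge h+\Gamma(\cT)-\frac12\Esum I_\omega(\cT_e;\cT_{\bar e}\mid Y_e)$.
The last information is at most $I_\omega(X_{T_e};X_{T_{\bar e}})$ minus the information between the two halves of $Y_e$.
This difference is bounded by $\log C$ and tends to $0$ as $R\to\infty$.\qed

\subsection{Proof of Lemma~\ref{lem:pruning}}

If $\cT_e$ were generated by a factor that is determined by its values on the descendants of $e$, the lemma would follow directly from (A2).
A rounding of $\cT$ need not have this property.
We therefore round repeatedly until the result stabilizes, and we show that all the rounds together hardly increase $\Gamma$.

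\paragraph{Repeated rounding}
Fix $\eps>0$.
For parameters $s,M\in\N$, let $\Xi_e$ be the coloring of the top $s$ levels of $T_e$, provided that there are at most $M$ possible colorings of these levels.
Otherwise, let $\Xi_e$ be constant.
We number the possible values using the increments $\theta$.
Working in the product of the laws of $X_{T_e}$ and $X_{T_{\bar e}}$, write
\[
    W_e=W'_e+W''_e,\qquad W'_e=\E[W_e\mid X_{T_e},\Xi_{\bar e}].
\]
Choose $s$ and $M$ so that $\Esum\|W''_e\|_2\le\eps$.
Then choose $L\in\N$ with $(M/L)^2\le\eps$.

Let $\cC^0=\cT$.
For $i\ge1$, define
\begin{align*}
    \cB^i_e&=\bigvee_{e'\text{ child of }e}\cC^{i-1}_{e'},\\
    \xi^i_e&=\Big(\big\lfloor L\Pr\nolimits_\omega[\Xi_e=y\mid\cB^i_e]+U_e\big\rfloor\Big)_y,\\
    \cC^i_e&=\sigma\big(\xi^i_{e'}:e'=e\text{ or $e'$ is a descendant of }e\big).
\end{align*}
The $\xi^i$ are factors with a common finite range.
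In each of these systems, the $\sigma$-algebra of a child is contained in that of its parent.
It follows that $\cC^i_e\subseteq\cB^i_e\subseteq\cC^{i-1}_e$.

The probabilities in the definition of $\xi^i_e$ form a reverse martingale in $i$, so they converge.
They do not depend on $U_e$, so the probability that $\xi^i_e\ne\xi^{i+1}_e$ tends to $0$.
Moreover, $\xi^{i+1}_e$ is measurable with respect to $\cB^{i+1}_e$, which is generated by the values of $\xi^i$ on the descendants of $e$.
By Fano's inequality, we can fix $i$ with
\begin{equation}\label{eq:innovation}
    \Esum H_\omega(\xi^i_{\bar e}\mid\cB^{i+1}_{\bar e})\le\eps.
\end{equation}
Let $Y_e$ list the values of $\xi^i$ on $e$ and on $k$ generations of its descendants.
The length of this list is an integrable function of $\omega$, so (A2) applies to $Y$ by truncation.
For $e\in\partial o$, the list $Y_{\bar e}$ is determined by $\xi^i_{\bar e}$ and the other incoming lists.
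Hence,
\[
    0\le F(Y)\le\frac12\Esum I_\omega(Y_e;Y_{\bar e})-\E\TC_\omega\big((Y_e)_{e\in\partial o}\big)+\Esum H_\omega\big(\xi^i_{\bar e}\mid(Y_{e'})_{e'\in\partial o\setminus e}\big).
\]
Letting $k\to\infty$ and using~\eqref{eq:innovation}, we obtain $\Gamma(\cC^i)\ge-\eps$.

\paragraph{The cost of all rounds}
It suffices to show that $\Gamma(\cC^i)\le\Gamma(\cT)+O(\eps)$, where the implied constants from now on depend only on $C$ and $D$.
Consider the step from $\cC^{j-1}$ to $\cC^j$.
Replace the arguments of the total correlation one at a time.
The arguments other than $e$ always lie in $\cB^j_{\bar e}$, so the total correlation drops by at most $\sum_eI_\omega(\cC^{j-1}_e;\cB^j_{\bar e}\mid\cC^j_e)$.
By the chain rule and unimodularity, the first term of $\Gamma$ drops by at least $\Esum I_\omega(\cC^{j-1}_e;\cC^j_{\bar e}\mid\cC^j_e)$.
Thus,
\begin{equation}\label{eq:step}
    \Gamma(\cC^j)-\Gamma(\cC^{j-1})\le\Esum I_{j,e},
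    \qquad
    I_{j,e}=I_\omega\big(\cC^{j-1}_e;\cB^j_{\bar e}\mid\cC^j_e\vee\cC^j_{\bar e}\big).
\end{equation}

Fix $\omega$ and $e$, and work in the product measure again.
Let $P_j$ be the conditional expectation on $\cC^j_e$ in the first variable.
Let $E_j$ and $E'_j$ be the conditional expectations on $\cB^j_{\bar e}$ and $\cC^j_{\bar e}$ in the second variable.
Put $\Delta_j=P_{j-1}-P_j$ and $R_j=E_j-E'_j$.
The quantity $I_{j,e}$ is the relative entropy of the density $P_{j-1}E_jW$ with respect to the density $(P_{j-1}E'_jW)(P_jE_jW)/(P_jE'_jW)$.
The difference of these densities is
\[
    \Delta_jR_jW-\frac{(\Delta_jE'_jW)(P_jR_jW)}{P_jE'_jW}.
\]
Relative entropy is at most the $\chi^2$-divergence and all the densities are bounded below, so
\begin{equation}\label{eq:chi}
    I_{j,e}=O\big(\|\Delta_jR_jW\|_2^2+\|(\Delta_jE'_jW)(P_jR_jW)\|_2^2\big).
\end{equation}

Write $W'=\sum_yf_y\otimes1_{\Xi_{\bar e}=y}$, with at most $M$ terms and $0\le f_y\le C$.
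The value $\xi^j_{\bar e}$ determines $E_j1_{\Xi_{\bar e}=y}$ up to $1/L$, so $|R_j1_{\Xi_{\bar e}=y}|\le1/L$.
The projections $\Delta_j$ are mutually orthogonal.
Hence,
\[
    \sum_j\|\Delta_jR_jW\|_2^2\le2(CM/L)^2+2\|W''\|_2^2.
\]
For the second term of~\eqref{eq:chi}, note that $|P_jR_jW'|\le CM/L$ and $E'_j[(P_jR_jW'')^2]\le P_jE'_j[(W'')^2]$.
By Jensen's inequality, $(\Delta_jE'_jW)^2\le E'_j[(\Delta_jW)^2]$.
As $E'_j$ is self-adjoint, the sum of the second terms over $j$ is at most
\[
    2\int\Big(\sum_j(\Delta_jW)^2\Big)\Big((CM/L)^2+\sup_jP_jE'_j[(W'')^2]\Big).
\]
The first factor is bounded in $L^2$ by Burkholder's square function inequality, since $W$ is bounded.
The supremum is taken along a reverse martingale, so by Doob's inequality its $L^2$ norm is at most $2\|(W'')^2\|_2=O(\|W''\|_2)$.
Altogether, $\sum_jI_{j,e}=O(\eps+\|W''_e\|_2)$.
Summing~\eqref{eq:step} gives $\Gamma(\cT)\ge\Gamma(\cC^i)-O(\eps)\ge-O(\eps)$, and $\eps$ was arbitrary.\qed

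\section{From processes to colorings}\label{sec:realization}

Here we prove Proposition~\ref{prop:realization}.
We plant a coloring and show that the planted graph has small relative entropy with respect to $\GG(K)$.
This needs an upper bound on the entropy of the planted coloring given the graph.

\subsection{Entropy of colorings}

Independent increments do not define heights on a graph with cycles.
The next lemma shows that the chain rule nevertheless holds, as an inequality, on every sufficiently random graph.
The proof uses pinning~\cite{Montanari,CKPZ} and is related to the interpretation of the Bethe entropy by graph covers~\cite{Vontobel}.

\begin{lemma}\label{lem:chainrule}
    Fix $M,R$.
    Let $G$ be a random graph with $\KL(G\,\|\,\GG(K))=O(N)$ and let $\sigma$ be a random $q$-coloring of it.
    Let $G^-$ be a spanning subgraph determined by $G$, with degrees at most $M$ and girth greater than $2R+1$.
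    Give its edges independent increments $\theta$.
    Let $S(v)$ be the set of vertices of the $R$-ball of $v$ in $G^-$ that are lower than $v$, with heights computed within this ball.
    Then
    \[
        H(\sigma\mid G)\le\sum_vH(\sigma_v\mid\sigma_{S(v)},G,\theta)+o(N).
    \]
\end{lemma}
\begin{proof}
    All balls are taken in $G^-$.
    Let $Y_v$ and $Y_e$ be the lists of colors on $B_R(v)$ and $B_R(e)$, in a fixed order of $V$.

    Reveal each $Y_y$ at an independent exponential time of mean $1$, and let $\Pi_p$ be the data revealed by time $p$.
    We have $-\frac d{dp}H(Y_x\mid G,\Pi_p)=\sum_yI(Y_x;Y_y\mid G,\Pi_p)$.
    Thus, for some $p\le\sqrt{\max K}$, the data $\Pi=\Pi_p$ satisfy
    \begin{equation}\label{eq:pinning}
        \sum_{x,y}K(x,y)\,I(Y_x;Y_y\mid G,\Pi)=O(N\sqrt{\max K})=o(N).
    \end{equation}
    Also, $H(\sigma\mid G)\le H(\sigma\mid G,\Pi)+o(N)$.
    Let $\nu$ be the law of $\sigma$ given $(G,\Pi)$, and let $\nu_v,\nu_e$ be the laws of $Y_v,Y_e$ under $\nu$.

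    Fix $\delta>0$ and $k\in\N$.
    Choose $\hat\nu_v,\hat\nu_e$ from a fixed finite set of positive distributions so that $\nu_v\le e^\delta\hat\nu_v$ and $\nu_e\le e^\delta\hat\nu_e$.
    Draw $k$ independent colorings from $\nu$, with lists $Y^i_v,Y^i_e$.
    Let $t_v$ consist of $\hat\nu_v$, the lists $Y^1_v,\dots,Y^k_v$, and, for each edge $e$ of $G^-$ at $v$, the distribution $\hat\nu_e$ and the positions of $Y_e$ within $Y_v$.
    It contains no names of vertices.
    For $t=(t_v)_v$, we have
    \[
        H(t)\le O(N)+k\,\E\sum_v\big(H(\nu_v)+\delta\big).
    \]
    Here and below, the terms $O(N)$ do not depend on $k$.

    For distinct $x,y\in V$, define a function of $t$ by
    \[
        Z_{xy}=e^{-2k\delta}\sum_{e\ni x,\;e'\ni y}1[\hat\nu_e=\hat\nu_{e'}]\prod_{i\le k}\frac{1[Y^i_e=Y^i_{e'}]}{\hat\nu_e(Y^i_e)}.
    \]
    Given $(G,\Pi)$, a non-zero summand has mean $\big(e^{-2\delta}\sum_u\nu[Y_e=Y_{e'}=u]/\hat\nu_e(u)\big)^k$.
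    The inner sum is at most $e^\delta$ if $Y_x$ and $Y_y$ are independent under $\nu$.
    By Pinsker's inequality, the mean is at most $1$ whenever their mutual information is small enough.
    In any case, it is bounded independently of $n$.
    So~\eqref{eq:pinning} gives $\E\sum K(x,y)Z_{xy}\le M^2DN+o(N)$.

    Apply~\eqref{eq:DV} to the law of $G$ given $t$ and the function $\sum_{xy\in E(G)}\log(1+Z_{xy})$.
    Under $\GG(K)$, the logarithm of its exponential moment is $\sum_{\{x,y\}}K(x,y)Z_{xy}$.
    For an edge of $G^-$, keep only the summand in which $e=e'$ is this edge.
    We get
    \[
        I(t;G)+\KL(G\,\|\,\GG(K))\ge k\,\E\sum_{e\in E(G^-)}\big(H(\nu_e)-2\delta\big)-O(N).
    \]
    As $t$ and $G$ determine the $k$ colorings, we have $kH(\sigma\mid G,\Pi)\le H(t)-I(t;G)$.
    Divide by $k$, and let $n\to\infty$, $k\to\infty$ and $\delta\to0$ in this order.
    This gives
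    \begin{equation}\label{eq:bethe}
        H(\sigma\mid G)\le\E\Big[\sum_vH(\nu_v)-\sum_{e\in E(G^-)}H(\nu_e)\Big]+o(N).
    \end{equation}

    Expand each entropy in~\eqref{eq:bethe} by the chain rule, in the order of heights within the respective ball.
    A vertex $w$ occurs in the terms of the vertices and edges of the tree $B_R(w)$.
    Pair each vertex $v\ne w$ of this tree with the first edge $e$ on the path from $v$ to $w$.
    We have $B_R(e)\subseteq B_R(v)$ and the two orders agree.
    So the term of $w$ in $H(\nu_v)$ is at most its term in $H(\nu_e)$.
    Only $H_\nu(\sigma_w\mid\sigma_{S(w)})$ remains, and we finish by dropping $\Pi$ from the conditioning.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:realization}}

Fix $r$ and $0<\eps<1$.
Let $S$ be the set of vertices of $B_R(o)$ with negative height.
Choose $R>r$ so that $F_R\ge h-\eps$ and $\E\, H_\omega(X_o\mid X_S)\le h+\eps$.

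For $k>R$, the \emph{view} of a vertex is its $k$-ball, truncated as in the definition of $k$-codes, with the cells of labels, with colors up to distance $R$, and without marks.
There are finitely many views that are trees.
Take the decoration from Lemma~\ref{lem:environment}(ii).
By Lemmas~\ref{lem:entropyform} and~\ref{lem:environment} and martingale convergence, we can fix $k$ so that
\begin{enumerate}[(i)]
    \item $\Phi-\frac{\bar d}2\log\ell_k\ge h-2\eps$,
    \item the truncation affects $B_R(o)$ with probability at most $\eps$,
    \item there is a rule that receives the view of $o$ with only the colors on $S$ shown, and predicts $X_o$ by a positive distribution $\pi$ with $\E[-\log\pi(X_o)]\le h+2\eps$.
\end{enumerate}

Let $\cD_n$ be the sets from Lemma~\ref{lem:counting}(ii).
Call a pair $(G,\sigma)$ \emph{good} if it underlies a member of $\cD_n$.
On $T$, the outgoing colored codes at a vertex are computed from its color, its cell, and the incoming colored codes and rounded marks.
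By (E1), this recursion holds at all but $o(N)$ vertices of any member of $\cD_n$.
By tameness, all but $o(N)$ edges carry the true colored codes, that is, those read in the universal cover from $\sigma$, $a$ and the rounded marks.
Also, there are $N(\bar d/2+o(1))$ edges.
So a good pair underlies at most $\ell_k^{N\bar d/2}e^{o(N)}$ decorations in $\cD_n$.
Let $Z$ be the expected number of colorings $\sigma$ such that $(\GG(K),\sigma)$ is good.
By (i),
\[
    \log Z\ge N(h-2\eps-o(1)).
\]

Choose a good pair $(G,\sigma)$ with probability $\Pr[\GG(K)=G]/Z$.
Given $G$, the coloring is uniform among the good ones, so
\begin{equation}\label{eq:planting}
    \KL(G\,\|\,\GG(K))=H(\sigma\mid G)-\log Z.
\end{equation}
The law of $G$ has density at most $q^N/Z=e^{O(N)}$ with respect to $\GG(K)$.
By Fact~\ref{fact:cycles}, a.a.s.\ we can destroy all its cycles of bounded length by deleting $o(N)$ edges.
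Therefore, the empirical law of views in $(G,a,\sigma)$ converges in probability to the law of the view of $o$.

Obtain $G^-$ by deleting these edges and the edges at vertices of degree greater than $M$.
By tameness, this changes an arbitrarily small proportion of views if $M$ is large.
We bound each term in Lemma~\ref{lem:chainrule} by the mean logarithmic loss of the rule from (iii).
The loss is bounded, so for large $M$ we obtain $H(\sigma\mid G)\le N(h+3\eps+o(1))$.
By~\eqref{eq:planting}, eventually $\KL(G\,\|\,\GG(K))\le6\eps N$.

Let $f$ be the least number of edits, capped at $N$, after which a graph has a coloring with $r$-statistic within $2\eps$ of that of $X$.
By (ii), a.a.s.\ $f(G)=0$.
Formula~\eqref{eq:DV} for the function $-\sqrt\eps f$ and Fact~\ref{fact:concentration} give
\[
    \E f(\GG(K))\le(6+D)\sqrt\eps\,N+o(N).
\]
By Fact~\ref{fact:concentration}, the same bound holds a.a.s.
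Since $\eps$ was arbitrary, Fact~\ref{fact:tame} concludes the proof.\qed

\section{Inverse theorem}\label{sec:inverse}

Here we show that the assumptions of Theorem~\ref{thm:monotone} and Corollary~\ref{cor:preservation} are also necessary, once all average degrees are considered.

\begin{theorem}\label{thm:inverse}
    Let $\seq{K}$ and $\seq{K}'$ be sequences of hosts.
    \begin{enumerate}[(i)]
        \item We have $\seq{K}\preceq\seq{K}'$ if and only if $\GG(c\seq{K})\preceq\GG(c\seq{K}')$ for every $c>0$.
        \item The sequence $\seq{K}$ is action convergent if and only if $\GG(c\seq{K})$ is local-global convergent for every $c>0$.
    \end{enumerate}
    In both cases, it suffices to test an unbounded set of values of $c$.
\end{theorem}
\begin{proof}
    The forward implications are Theorem~\ref{thm:monotone} and Corollary~\ref{cor:preservation}.
    Let $c\ge1$ and let $A$ be the adjacency matrix of $\GG(cK)$.
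    Apply Fact~\ref{fact:concentration} with $s=c^{-1/2}$ to $\frac12g^\top Af$ for all $4^N$ pairs of sign vectors $f,g$.
    We obtain that a.a.s.
    \[
        \sup_{f\in[-1,1]^V}\|Af/c-Kf\|_1\le2(D+2)/\sqrt c.
    \]
    The same holds for $K'$ and the adjacency matrix $A'$ of $\GG(cK')$.

    Take $f=(f_1,\dots,f_k)$ on $V$ and round it to multiples of $\delta$, which changes each $Kf_i$ by at most $D\delta$.
    Now $f$ is a coloring with boundedly many colors, and its $1$-statistic determines the law of $(f,Af/c)$.
    If $\GG(c\seq{K})\preceq\GG(c\seq{K}')$, then a.a.s.\ every such $f$ has a counterpart $f'$ on $V'$ for which the law of $(f',A'f'/c)$ differs by $o(1)$.
    So the laws of $(f,Kf)$ and $(f',K'f')$ are at distance $O_{k,D}(c^{-1/4})+o(1)$.
    Letting $c\to\infty$ and $\delta\to0$ proves (i).
    Part (ii) follows by applying (i) to pairs of subsequences.
\end{proof}

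\section{Applications}\label{sec:applications}

We first use the comparison theorem to transfer results on $G(n,c/n)$ to arbitrary regular hosts.
Then we list new convergent sequences.
For a graph $H$, we write $H(p)$ for the random subgraph that keeps each edge independently with probability $p$.

\subsection{Regular hosts}

\begin{corollary}\label{cor:least}
    Let $H_n$ be $\Delta_n$-regular simple graphs with $\Delta_n\to\infty$, and let $c>0$.
    Then
    \[
        \big(G(n,c/n)\big)_{n\in\N}\preceq\big(H_n(c/\Delta_n)\big)_{n\in\N}.
    \]
    The reverse relation holds for every $c$ if and only if the adjacency matrices $A_n$ of $H_n$ satisfy $\sup_{|f|\le1}\|A_nf/\Delta_n-\langle f,1\rangle\|_1\to0$.
\end{corollary}
\begin{proof}
    The complete host sends $f$ to the constant $c\langle f,1\rangle$, up to $o(1)$.
    Given a tuple $f$ of functions on $[n]$, define $f'$ on $V(H_n)$ by independent samples from the law of $f$.
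    By Chebyshev's inequality, $A_nf'/\Delta_n$ is within $O(\Delta_n^{-1/2})$ of $\langle f,1\rangle$ in mean.
    Thus, Theorem~\ref{thm:monotone} applies.
    The second statement is Theorem~\ref{thm:inverse}(i).
\end{proof}

An independent set, a cut or a bisection is a $2$-coloring, and an error $o(1)$ in its $1$-statistic can be repaired at $o(N)$ vertices.
So, per vertex and up to $o(1)$, the independence number and the maximum cut of $H_n(c/\Delta_n)$ are a.a.s.\ at least those of $G(n,c/n)$.
Likewise, its minimum bisection is at most that of $G(n,c/n)$.
By Frieze's theorem~\cite{Frieze}, the independence ratio is at least $(2-o_c(1))\log c/c$.
This is twice what local algorithms attain on the Poisson tree~\cite{RV}.
By~\cite{DMS}, the maximum cut has at least $(c/4+P_*\sqrt{c/4}-o_c(\sqrt c))N$ edges, where $P_*\approx0.7632$ is the Parisi constant.
Complete hosts show that both bounds are sharp.

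\subsection{New convergent sequences}

\begin{example}\label{ex:dense}
    Let $H_n$ be a convergent sequence of dense graphs with $N\to\infty$ vertices.
    Their adjacency matrices divided by $N$ are action convergent~\cite{action}.
    Hence, $H_n(c/N)$ is local-global convergent for each $c$.
    In the same way, the inhomogeneous random graphs of~\cite{BR} converge for every bounded kernel.
\end{example}

\begin{example}\label{ex:cube}
    Let $K_d$ be the adjacency matrix of the $d$-dimensional hypercube divided by $d$.
    For $m\le d$, split the coordinates into $m$ blocks of almost equal size, and let $\pi$ sum each block modulo $2$.
    The map $\pi$ preserves the uniform measure, and $K_d(f\circ\pi)=(K_mf)\circ\pi+O(m/d)$ for $|f|\le1$.
    So $S_k(K_m)$ lies in an $O_k(m/d)$-neighborhood of $S_k(K_d)$.
    The profiles lie in a compact space, and any two of their limit points contain each other.
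    Thus, the hypercubes are action convergent, and their random subgraphs with edge probability $c/d$ are local-global convergent as $d\to\infty$.
\end{example}

Finally, we return to gadget construction and structural convergence.
Let $\mathbf{F}$ be a finite graph with two roots that are exchanged by an automorphism.
As in~\cite{gadget}, the graph $G*\mathbf{F}$ is obtained by replacing each edge of $G$ by a copy of $\mathbf{F}$.
The Stone pairing $\langle\phi,\mathbf{A}\rangle$ is the probability that a uniformly random tuple satisfies $\phi$ in $\mathbf{A}$.

\begin{corollary}\label{cor:gadget}
    If $\seq{K}$ is an action convergent sequence of hosts, then $\GG(\seq{K})*\mathbf{F}$ is local-global convergent.
    In particular, let $\phi$ be a local formula in the language of graphs with additional unary symbols.
    Then the maximum of $\langle\phi,\mathbf{A}\rangle$ over all lifts $\mathbf{A}$ of $\GG(K_n)*\mathbf{F}$ converges in probability to a constant.
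\end{corollary}
\begin{proof}
    It suffices to show that the operation preserves $\preceq$ for tame graphs.
    Ignore the edges at vertices of degree greater than a large $M$ and the $o(N)$ parallel edges.
    Give the vertices $M^2+1$ names so that vertices at distance at most $2$ have distinct names.
    A coloring of $G*\mathbf{F}$ is then encoded by a coloring of $G$ with boundedly many colors.
    Each vertex stores its color, its name, and the colorings of its gadgets indexed by the names of its neighbors.
    Imitate this coloring in the other graph and decode each gadget at the end with the smaller name, using a default coloring where the decoding fails.
    By tameness, the error in each statistic tends to $0$ as $n\to\infty$ and then $M\to\infty$.

    For the second statement, the vertices of a random tuple are a.a.s.\ far apart.
    So $\langle\phi,\mathbf{A}\rangle$ is, up to $o(1)$, a uniformly continuous function of an $r$-statistic of the lift.
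\end{proof}

\section{Conclusions and future work}

We have shown that the action limit of a sequence of hosts and the local-global limits of its sparsifications determine each other, together with their natural orders.
In this sense, action convergence of graphs of growing degree can be observed on sparse random samples.

Our results concern local formulas and tolerate errors at $o(N)$ vertices.
They say nothing about sentences that a lift must satisfy exactly, and the proof gives no rate of convergence.

The counting in Section~\ref{sec:counting} relies on permanents and thus on edges having two ends.
An extension to relational structures would cover structured ensembles of random constraint satisfaction problems.

\begin{question}
    Which notion of convergence of weighted hypergraphs is equivalent to local-global convergence of all their sparsifications?
\end{question}

The second question asks how much of the host is visible at a single average degree.

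\begin{question}
    Fix $c>0$.
    For which sequences of hosts do we have $\GG(c\seq{K})\preceq\GG(c\seq{K}')$?
\end{question}

\end{document}
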